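# Maximal variation and a Torelli theorem for linear sections of non-uniruled varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beauville conjectured that every ample line bundle on a non-uniruled projective manifold has maximal variation. We prove this for all very ample line bundles, and show that it fails for ample ones in every dimension at least two. The positive result extends to linear sections of at least half the dimension. Above half the dimension we prove more: every birational map from a general linear section to another smooth linear section comes from a projective automorphism of the ambient variety. We also prove maximal variation for the hyperplane sections of smooth cubics, the last open case among hypersurfaces.

## 1. Introduction

We work over $\mathbb C$. Let $L$ be a line bundle on a smooth projective variety $X$ of dimension $n\ge2$, and suppose the general member of $|L|$ is smooth and connected. One says that $L$ has *maximal variation* if a general member of $|L|$ is isomorphic to only finitely many members.

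**Conjecture** (Beauville [Be]). *If $X$ is not uniruled, every ample line bundle on $X$ has maximal variation.*

### Previous results

- The most general result is due to Bricalli and Pirola [BP]. They prove maximal variation for very ample $L$ when $h^{n,0}(X)\neq0$ and $h^{n-1,0}(X)=0$, and in some further cases.
- The conjecture holds for K3 surfaces (Dutta–Huybrechts [DH], Bakker [Ba]), and for hyperkähler manifolds and abelian varieties [Be].
- Chen and Gounelas [CG] treat non-uniruled surfaces whose Néron–Severi group is generated by an ample, base point free $L$. There they obtain finiteness for every smooth member.
- For smooth hypersurfaces of degree $d$ in $\mathbb P^r$, variation of linear sections was studied by Harris, Mazur and Pandharipande [HMP]. Patel, Riedl and Tseng [PRT] prove maximal variation of $k$-plane sections for $d\ge r+3$ and $k\ge 2r/3$, and for smaller $k$ when $d$ is larger.
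- Boij, Migliore, Miró-Roig and Nagel [BMMN] settle hyperplane sections of hypersurfaces for all $d\ge4$. For $d=3$ the statement was known for threefolds and for general cubics (see [Be]).
- Generic injectivity of the moduli map has been studied for sufficiently ample $L$ [Gr] and for general hypersurfaces [Pa].

### New results

In Theorems A and B, let $X,X'\subset\mathbb P^N$ be smooth, nondegenerate, non-uniruled varieties of dimension $n$. The main case is $X'=X$. Write $n=m+c$ with $m,c\ge1$, and let $G$ be the Grassmannian of linear subspaces $\Lambda\subset\mathbb P^N$ of codimension $c$. A *smooth section* is a scheme-theoretic intersection with some $\Lambda\in G$ that is smooth of dimension $m$.

**Theorem A.** *Assume $c\le m$. For general $\Lambda\in G$, there are only finitely many $\Lambda'\in G$ such that $X'\cap\Lambda'$ is a smooth section birational to $X\cap\Lambda$. In particular, every very ample line bundle on a non-uniruled projective manifold of dimension at least $2$ has maximal variation.*

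For hypersurfaces in $\mathbb P^r$, this gives maximal variation of $k$-plane sections when $d\ge r+1$ and $k\ge (r+1)/2$.

**Theorem B.** *Assume $c<m$. For general $\Lambda\in G$, every birational map from $X\cap\Lambda$ to a smooth section of $X'$ is the restriction of a projective transformation taking $X$ onto $X'$.*

So for $n\ge3$, the moduli map of hyperplane sections is generically injective modulo the projective automorphisms of $X$.

**Theorem C.** *The hyperplane sections of every smooth cubic hypersurface of dimension $n\ge4$ have maximal variation.*

Together with [BMMN] and [Be], this gives maximal variation of hyperplane sections for all smooth hypersurfaces of degree at least $3$ and dimension at least $2$, except cubic surfaces, where it fails for dimension reasons.

**Proposition D.** *For every $n\ge2$ there is a smooth projective $n$-fold with ample canonical bundle and an ample line bundle $L$ such that $|L|$ is a pencil whose general members are smooth, connected and all isomorphic. Thus the conjecture is false as stated.*

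We do not decide the case of line bundles that are ample and base point free but not very ample. We also do not know whether the bounds on $c$ are necessary.

### Method

Residues describe forms on the hyperplane sections by forms on $X$. This description persists across the singular sections, and badly singular sections occur only in high codimension. Schnell [Sch] uses this to extend the Hodge bundles over the whole linear system and to prove that the extensions are positive.

We use similar facts for pluricanonical forms, for which Hodge modules are not needed. The codimension bound of §2 produces *complete* families of mildly singular sections through a fixed point. In §3 we compare two residue descriptions of the relative canonical bundle of such a family, and find that certain curves have degree zero. Theorem C combines Griffiths residues with a monodromy argument modelled on [Ba]; compare also [BP].

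### Notation for §§2–4

Put $L=\mathcal O_X(1)$, $M=K_X+cL$, and define $L',M'$ on $X'$ likewise. The canonical class of a non-uniruled projective manifold is pseudoeffective [BDPP], so $M$ and $M'$ are big. Fix $k>0$ and effective divisors $D,D'$ with
$$kM\sim L+D,\qquad kM'\sim L'+D'. \tag{1}$$
A very general point of $X$ or $X'$ lies on no rational curve.

Write $Y_\Lambda=X\cap\Lambda$ and $G_x=\{\Lambda\in G: x\in\Lambda\}$. The incidence variety $\mathcal X\subset G\times X$ is a bundle over $X$ with fibres $G_x$.

## 2. Singular sections

Call $Y_\Lambda$ *mild* if it is integral of dimension $m$ and, near each singular point, it is a hypersurface in a smooth $(m+1)$-fold whose equation has Hessian of rank at least $2$.

**Lemma 2.1.** *There is a closed subset $B\subset G$ of codimension at least $m+1$ such that $Y_\Lambda$ is mild for $\Lambda\notin B$. For general $x\in X$, the set $B\cap G_x$ has codimension at least $m+1$ in $G_x$.*

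*Proof.* Let $g=\dim G$, so that $\dim\mathcal X=g+m$. Let $\Sigma\subset\mathcal X$ be the locus where the map $T_xX\to T_x\mathbb P^N/T_x\Lambda$ is not surjective, and $\Sigma_2$ the locus where it has corank at least $2$. Both are bundles of Schubert varieties over $X$. Hence:

- $\Sigma$ is irreducible of codimension $m+1$, so of dimension $g-1$.
- $\Sigma_2$ is empty or has codimension $2(m+2)$, so its image in $G$ has codimension at least $m+4$.
- $\Sigma_1=\Sigma\smallsetminus\Sigma_2$, with its determinantal scheme structure, is smooth.

*The Hessian.* At a point of $\Sigma_1$, the scheme $Y_\Lambda$ is defined by one equation $h$ in a smooth $(m+1)$-fold. The fibre of $\Sigma_1\to G$ is the scheme $h=dh=0$, whose tangent space is the kernel of the Hessian.

Where the Hessian has rank at most $1$, the differential of $\Sigma_1\to G$ therefore has rank at most $g-1-m$. The image of this locus has dimension at most $g-1-m$ [Ha, III.10.6]. Outside this image and that of $\Sigma_2$, every $Y_\Lambda$ has dimension $m$ and has the required singularities.

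*Some singular section is integral.* Let $X_1$ be a very general linear section of $X$ of dimension $m+1$. It contains a point lying on no rational curve, so it is not uniruled. By projective biduality, a general tangent hyperplane of $X_1$ is tangent along a linear space. These linear spaces sweep out a dense subset of $X_1$, so they are points. The Hessian computation, applied to $X_1$, shows that a general tangent hyperplane section $Y$ has exactly one singular point, a node. Also $Y$ is connected.

If $m\ge2$, then $Y$ is normal, hence integral. Suppose $m=1$ and $Y$ is reducible. Then $Y=C_1+C_2$ with $C_i$ smooth and $C_1\cdot C_2=1$, so $C_i^2=\deg C_i-1\ge0$. The Hodge index theorem gives $C_1^2C_2^2\le1$. One of the $C_i$ is thus a line or conic of nonnegative self-intersection. This makes $X_1$ uniruled, a contradiction.

*Non-integral sections.* Being integral of dimension $m$ is an open condition on $\Lambda$. Let $B_0$ be the set where $Y_\Lambda$ has dimension $m$ but is not integral. By the previous step, the preimage of $B_0$ in $\Sigma$ has dimension at most $g-2$.

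For $\Lambda\in B_0$, the scheme $Y_\Lambda$ is connected and Cohen–Macaulay but not normal. Its singular locus therefore has dimension at least $m-1$. Hence $\dim B_0\le g-m-1$. This proves the first assertion.

Finally, $\mathcal X\to G$ is smooth outside $\Sigma$, and $\Sigma$ has codimension $m+1$. So the preimage of $B$ has codimension at least $m+1$ in $\mathcal X$. Restricting to a general fibre of $\mathcal X\to X$ gives the second assertion. ∎

**Lemma 2.2.** *Let $x$ be as in Lemma 2.1, let $\Lambda\in G_x\smallsetminus B$, and let $T\subset T_\Lambda G_x$ be a subspace of dimension at most $m$. Then there is a projective variety $\Pi\subset G_x\smallsetminus B$ that passes through $\Lambda$ and is smooth there with tangent space $T$.*

*Proof.* In the Plücker embedding, consider the quadrics through $\Lambda$ whose differential vanishes on $T$. Their only base point is $\Lambda$. Intersect $G_x$ with $\dim G_x-\dim T$ general such quadrics. The result is smooth at $\Lambda$ with tangent space $T$, and it misses $B\cap G_x$ for dimension reasons. Take its component through $\Lambda$. ∎

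## 3. The residue argument

A *family* consists of the following data.

- A smooth irreducible variety $S$ with morphisms $\beta,\gamma:S\to G$, such that all $Y_s=X\cap\beta(s)$ and $Y'_s=X'\cap\gamma(s)$ are smooth sections. Let $W\subset S\times X$ and $W'\subset S\times X'$ be the total spaces.
- An $S$-isomorphism $\Phi$ from an open set $W^\circ\subset W$ that meets every fibre onto an open subset of $W'$.

Write $\pi:W\to S$ and $\varphi:W\to X$ for the projections. Let $f:W^\circ\to X'$ be $\Phi$ followed by the projection to $X'$.

**Lemma 3.1.** *Finitely many families contain all triples $(\Lambda,\Lambda',\theta)$ in which $\theta:X\cap\Lambda\dashrightarrow X'\cap\Lambda'$ is a birational map of smooth sections.*

*Proof.* By adjunction and (1), $kK_Y-L|_Y$ is effective for a general smooth section $Y$ of $X$. By semicontinuity it is effective for every smooth section. The same holds for $X'$.

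Let $\Gamma\subset Y\times Y'$ be the graph of $\theta$, and let $\widetilde\Gamma$ be a resolution. Then $2kK_{\widetilde\Gamma}-L-L'$ is effective, where we omit pullbacks. Hence
$$(L+L')^m\cdot\Gamma\le(2k)^m\operatorname{vol}(K_Y).$$
The right side is bounded independently of $Y$, because $K_Y=M|_Y$ and $aL-M$ is very ample for some $a$.

So the graphs are integral subvarieties of bounded degree in $X\times X'$. The triples therefore form a constructible subset of a finite type part of $G\times G\times\operatorname{Hilb}(X\times X')$. Stratify this set by noetherian induction. ∎

The following proposition is the core of the paper.

**Proposition 3.2.** *Consider a family with $\dim S=c+1$ and $f$ dominant. Suppose there is a point $(s_0,x)\in W^\circ$ such that $x\notin D$, $f(s_0,x)\notin D'$, and the closure of $\beta(S)$ lies in $G_x\smallsetminus B$. Then $\ker df\subset\ker d\varphi$ at every point of $W^\circ$ where $df$ is surjective.*

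*Proof.* Choose a smooth projective compactification $\overline S$ to which $\beta$ extends, and put $\overline W=\overline S\times_G\mathcal X$. Keep the names $\pi,\varphi$ for its projections. The map $\pi$ is flat with mild fibres, so $\overline W$ is integral of dimension $n+1$. It contains the section $\overline S\times\{x\}$.

*Step 1: $\overline W$ has canonical singularities.* Near a singular point of a fibre, the Morse lemma with parameters writes $\overline W$ as
$$uv=h(z,s),\qquad z\in\mathbb C^{m-1},\ s\in\overline S.$$
Here $h\not\equiv0$, because the general fibre is smooth. Restricting $(z,s)$ to a general smooth curve germ gives a surface singularity $uv=t^j$.

Thus $\overline W$ is locally the total space of a deformation of a rational singularity over a smooth base. By [El] it has rational singularities. Being Gorenstein, it is canonical. In particular it is normal.

*Step 2: general fibres of $f$ are complete.* Let $U\subset\overline W$ be the domain of definition of $f:\overline W\dashrightarrow X'$. Its complement has codimension at least $2$. Resolve $f$ by a projective birational morphism $p:Z\to\overline W$ and a morphism $q:Z\to X'$.

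By Hacon and McKernan [HM], the fibres of a resolution of a klt variety are rationally chain connected. For $w\notin U$, the set $q(p^{-1}(w))$ is not a point, so it is covered by rational curves. Since $X'$ is not uniruled, the closed set $q(p^{-1}(\overline W\smallsetminus U))$ is not all of $X'$. The fibres of $f|_U$ over its complement are complete.

*Step 3: comparing residues.* If $\ell_1,\dots,\ell_c$ are equations of $\Lambda$, the Poincaré residue $\omega\mapsto\operatorname{Res}\,\omega/(\ell_1\cdots\ell_c)$ identifies $M|_{Y_\Lambda}$ with the canonical bundle of $Y_\Lambda$. In families this gives
$$K_{\overline W/\overline S}\sim\varphi^*M+\pi^*\beta^*\mathcal O_G(1),$$
and there is a similar formula on $W'$.

On $U\cap W$, the map $\Phi=(\pi,f)$ is a birational morphism to the smooth variety $W'$. Let $R$ be the closure in $\overline W$ of its ramification divisor. By Zariski's main theorem, $\Phi$ contracts every component of $R$. Hence $f(R\cap U)$ has dimension at most $n-1$. Note also that $R\cap W^\circ=\emptyset$.

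The ramification formula says that, on $U\cap W$, the class $\varphi^*M-f^*M'-R$ is pulled back from $S$. Since $\pi$ is flat with *integral* fibres, every prime divisor of $\overline W$ lying over $\overline S\smallsetminus S$ is the pullback of a prime divisor of $\overline S$. So there is a divisor $A$ on $\overline S$ with
$$\varphi^*M+\pi^*A\sim f^*M'+R\quad\text{on }U. \tag{2}$$

*Step 4: $kA$ is effective.* Choose a hyperplane section $H'$ of $X'$ that misses $f(s_0,x)$. By (1), (2) and normality, the closure of $f^*(H'+D')+kR$ is an effective Cartier divisor on $\overline W$ in the class $k(\varphi^*M+\pi^*A)$.

This divisor does not contain $(s_0,x)$. Restrict it to $\overline S\times\{x\}$, where $\varphi^*M$ is trivial. We obtain $kA\sim A_0$ with $A_0$ effective.

*Step 5: conclusion.* Let $w\in W^\circ$ be general, and let $C$ be the component through $w$ of the fibre of $f|_U$. It is a complete curve by Step 2, and it is disjoint from $R$ by Step 3. So the right side of (2) has degree zero on $C$. Therefore
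$$0=\varphi^*L\cdot C+\varphi^*D\cdot C+\pi^*A_0\cdot C.$$
Since $w$ is general and $x\notin D$, we have $\varphi(w)\notin D$ and $\pi(w)\notin A_0$. All three terms are thus nonnegative. It follows that $\varphi^*L\cdot C=0$, so $\varphi$ contracts $C$.

Hence $d\varphi$ kills $\ker df$ at a general point. On the open set where $df$ is surjective, $\ker df$ is a line subbundle of the tangent bundle, so the inclusion holds on all of that set. ∎

## 4. Proofs of Theorems A and B

**Proposition 4.1.** *Consider a family with $\beta$ and $\gamma$ both dominant.*

1. *If $c\le m$, then $\ker d\beta\subset\ker d\gamma$ at a general point of $S$.*
2. *If $c<m$, then $f=\psi\circ\varphi$ for a rational map $\psi:X\dashrightarrow X'$.*

*Proof.* Fix a general $s\in S$, so that $d\beta$ and $d\gamma$ are surjective at $s$. Put $\Lambda=\beta(s)$, and let $\widehat\Lambda\subset\mathbb C^{N+1}$ be its cone. Then
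$$T_\Lambda G=\operatorname{Hom}(\widehat\Lambda,\mathbb C^{N+1}/\widehat\Lambda).$$
For $y\in Y_s$, composing $d\beta$ with evaluation at a vector over $y$ gives a surjection $e_y:T_sS\to\mathbb C^c$. The maps $e_y$ attached to linearly independent points are jointly surjective.

For $w=(s,y)\in W^\circ$, define $e'_y:T_sS\to\mathbb C^c$ in the same way, using $d\gamma$ and the point $f(w)$. These two maps record the normal displacements of $Y_s$ at $y$ and of $Y'_s$ at $f(w)$. Consequently $d\pi$ identifies
$$\ker d_w\varphi\cong\ker e_y,\qquad \ker d_wf\cong\ker e'_y. \tag{3}$$

Choose $y\in Y_s$ general, and then $x\in Y_s$ general. Then $e_y$ is surjective on $\ker e_x$.

The map $e'_y$ is also surjective on $\ker e_x$. To see this, let $N_x$ and $N'$ be the images in $T_s^*S$ of the transposes of $e_x$ and $e'_y$. We need $N_x\cap N'=0$. The spaces $\mathbb P(N_x)$ for distinct $x$ are disjoint, so those that meet $\mathbb P(N')$ form a family of dimension at most $c-1$. Since $c-1<m=\dim Y_s$, a general $x$ has the required property.

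**Claim.** *Let $E\subset\ker e_x$ be a subspace of dimension $c+1$ on which $e_y$ and $e'_y$ are surjective. Assume $\dim d\beta(E)\le m$. Then $d_wf$ and $d_w\varphi$ have the same kernel on $(d_w\pi)^{-1}(E)$.*

By generality, $\Lambda\notin B$, $x$ is as in Lemma 2.1, $(s,x)\in W^\circ$, $x\notin D$ and $f(s,x)\notin D'$. The last condition uses that $\gamma$ is dominant.

Lemma 2.2 gives a projective $\Pi\subset G_x\smallsetminus B$ with tangent space $d\beta(E)$ at $\Lambda$. Since $\beta$ is a submersion at $s$, the preimage $\beta^{-1}(\Pi)$ is smooth at $s$, and its tangent space contains $E$. Choose a smooth irreducible locally closed $S_1\subset\beta^{-1}(\Pi)$ through $s$ with $T_sS_1=E$.

On the family restricted to $S_1$, both $f$ and $\varphi$ are submersions at $w$ with one-dimensional kernels. Proposition 3.2 applies and proves the claim.

*Proof of (1).* Suppose $v\in\ker d\beta$ and $d\gamma(v)\ne0$. Since $Y'_s$ spans $\gamma(s)$, we have $e'_y(v)\neq0$ for general $y$.

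Let $E_0\subset\ker e_x$ be a general subspace of dimension $c$. Both $e_y$ and $e'_y$ are isomorphisms on $E_0$. Put $E=E_0\oplus\mathbb Cv$, so that $\dim d\beta(E)\le c\le m$. The claim and (3) give
$$E\cap\ker e'_y=E\cap\ker e_y=\mathbb Cv,$$
a contradiction.

*Proof of (2).* Now $c+1\le m$, so the claim applies to a general $E\subset\ker e_x$ of dimension $c+1$. As $E$ varies, $E\cap\ker e_y$ is a general line in $\ker e_x\cap\ker e_y$. So $d_wf$, viewed on $\ker d_w\varphi\cong\ker e_y$, vanishes on $\ker e_x\cap\ker e_y$.

Choose two general points $x_1,x_2$ such that $y,x_1,x_2$ are linearly independent. The two subspaces $\ker e_{x_i}\cap\ker e_y$ span $\ker e_y$. Hence $df$ kills $\ker d\varphi$ at a general point of $W$.

It follows that $f^*\mathbb C(X')$ lies in the algebraic closure $K$ of $\varphi^*\mathbb C(X)$ in $\mathbb C(W)$. Let $\nu:\widehat X\to X$ be the normalization of $X$ in $K$. For general $s$, the preimage $\nu^{-1}(Y_s)$ is irreducible by Bertini's theorem [La, 3.3.1], and it is generically étale of degree $\deg\nu$ over $Y_s$. The map $W\dashrightarrow\widehat X$ provides a rational section over $Y_s$. Thus $\deg\nu=1$, and $f$ factors through $\varphi$. ∎

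**Corollary 4.2.** *Assume $c\le m$. In any family with $\beta$ dominant, $\gamma$ is also dominant, and $\ker d\beta=\ker d\gamma$ at a general point.*

*Proof.* Shrink $S$ so that $\beta$ is smooth and $\gamma$ is smooth onto a smooth locally closed subvariety of $G$. Let $S_2$ be the component of $\{(s_1,s_2):\gamma(s_1)=\gamma(s_2)\}$ that contains the diagonal.

The maps $\Phi_{s_2}^{-1}\circ\Phi_{s_1}$ form a family over $S_2$ between sections of $X$ and sections of $X$. Its two maps to $G$ are $\beta\circ\mathrm{pr}_1$ and $\beta\circ\mathrm{pr}_2$, and both are smooth. Proposition 4.1(1) gives
$$\ker d(\beta\circ \mathrm{pr}_1)\subset\ker d(\beta\circ \mathrm{pr}_2)$$
at a general point, and hence everywhere by continuity.

Apply this at $(s,s)$ to the vectors $(0,v)$ with $v\in\ker d\gamma$. We get $\ker d\gamma\subset\ker d\beta$. Since $d\beta$ has rank $\dim G$, so does $d\gamma$, and the two kernels agree. ∎

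**Proof of Theorem A.** Take the finitely many families of Lemma 3.1. A general $\Lambda$ lies in $\beta(S)$ only for those with $\beta$ dominant, and then $\beta$ is smooth along $\beta^{-1}(\Lambda)$. By Corollary 4.2 and continuity, $d\gamma$ kills $\ker d\beta$ wherever $\beta$ is smooth. So $\gamma$ is constant on each of the finitely many components of $\beta^{-1}(\Lambda)$.

For the last assertion, embed $X$ by the complete linear system and take $X'=X$, $c=1$. ∎

**Proof of Theorem B.** Again it suffices to treat one family with $\beta$ dominant. By Corollary 4.2, $\gamma$ is dominant too. Apply Proposition 4.1(2) to $\Phi$ and to $\Phi^{-1}$. We get $f=\psi\circ\varphi$ with $\psi:X\dashrightarrow X'$ birational. It remains to show that $\psi$ is linear.

Resolve $\psi$ by birational morphisms $p:Z\to X$ and $q:Z\to X'$, with $Z$ smooth and projective. Put $h=p^*L$ and $h'=q^*L'$. For general $s$, Bertini's theorem shows that $p^{-1}(Y_s)$ and $q^{-1}(Y'_s)$ are smooth and irreducible, with classes $h^c$ and $h'^c$. They share a dense open subset, so they are equal. Thus $h^c\equiv h'^c$.

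The numbers $a_i=h^{n-i}h'^i$ are positive, and they are log-concave by the Khovanskii–Teissier inequalities. They also satisfy $a_{i+c}=a_i$ for $0\le i\le n-c$. The ratios $a_{i+1}/a_i$ are therefore nonincreasing and periodic of period $c<n$. So they are all equal, and $a_c=a_0$ forces them to be $1$.

Two nef and big classes for which $\log a_i$ is affine in $i$ are proportional [BFJ, Theorem D]. Hence $h\equiv h'$. In particular $p$ and $q$ contract the same curves, so $\psi$ is an isomorphism. Identify $X'$ with $X$ through $\psi$, so that $L'\equiv L$.

Kodaira vanishing gives $H^i(X,L'\otimes L^{-i-1})=0$ for $1\le i\le c-1$. The Koszul resolution of $Y_s$ then shows that the equations of $\beta(s)$ define a surjection
$$H^0(X,L'\otimes L^{-1})^{\oplus c}\longrightarrow H^0(X,\mathcal I_{Y_s}\otimes L').$$
The target contains the equations of $\gamma(s)$. So the numerically trivial bundle $L'\otimes L^{-1}$ has a section, and is trivial. Moreover, the equations of $\gamma(s)$ are linear combinations of those of $\beta(s)$.

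As $s$ varies, the equations of $\gamma(s)$ span the space of linear forms on $X'$. The two spaces of linear forms have the same dimension, so they coincide. Hence $\psi$ is linear. ∎

## 5. Cubic hypersurfaces

Let $X=\{F=0\}\subset\mathbb P^{n+1}$ be a smooth cubic with $n\ge4$. We use the following facts.

**(a) Residues** (Griffiths and Macaulay; see [Vo, Chapter 6]). For a smooth cubic $Z=\{P=0\}$ of dimension $r$, with Jacobian ring $R(P)$, the map $A\mapsto\operatorname{Res}(A\,\Omega/P^{q+1})$ induces an isomorphism
$$R(P)_{3q+1-r}\cong H^{r-q,q}_{\rm prim}(Z).$$
Here $\Omega$ is the contraction of the volume form with the Euler field. The ring $R(P)$ is Gorenstein with socle in degree $r+2$. The least $q$ with $H^{r-q,q}_{\rm prim}(Z)\ne0$ is $\lceil(r-1)/3\rceil$, and this is less than $r/2$ when $r\ge3$.

**(b) Monodromy.** Let $\mathbb V$ be the local system of primitive (equivalently, vanishing) middle cohomology of the smooth hyperplane sections of $X$. It is absolutely irreducible. Its monodromy group is either finite, or Zariski dense in the symplectic or orthogonal group ([D2, I, 5.10] and [D2, II, §4.4]).

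Finite monodromy would make the Hodge filtration flat, by the theorem of the fixed part. Irreducibility would then force a single Hodge type, contrary to (a). As $\operatorname{rank}\mathbb V\ge10$, it follows that $\mathbb V$ remains absolutely irreducible under every finite index subgroup of the monodromy group.

**Proof of Theorem C.** Suppose the theorem fails. Isomorphisms between smooth cubics of dimension at least $3$ are linear. So the geometric generic hyperplane section has a one-parameter family of linear embeddings into $X$ with varying image. Spreading this out gives the following data.

- A smooth variety $T$, dominant and generically finite over the space of smooth hyperplane sections, with equations $Y_t=\{F_t=0\}\subset\mathbb P^n$ for these sections.
- A family of smooth connected affine curves $C_t$, which are complements of disjoint sections in a smooth projective family $\overline C_t$.
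- Injective linear maps $\iota_u:\mathbb C^{n+1}\to\mathbb C^{n+2}$, algebraic in $t\in T$ and $u\in C_t$, such that $F\circ\iota_u=F_t$ and the image of $\iota_u$ is not constant along $C_t$.

Let $f_t:Y_t\times C_t\to X$ be the resulting morphism.

*Step 1: a Künneth component vanishes.* Consider the component of $f_t^*$ given by
$$\kappa_t:H^n_{\rm prim}(X)\to\mathbb V_t\otimes H^1(C_t).$$
It is a morphism of mixed Hodge structures, and it is flat in $t$. By weights, its image lies in $\mathbb V_t\otimes H^1(\overline C_t)$. By flatness, the image lies in the subspace $Q$ of $\pi_1(T)$-invariants. This subspace is a Hodge substructure by the theorem of the fixed part [D1, §4.1].

By (b) and Schur's lemma, the contraction
$$Q\otimes\mathbb V_t^\vee\longrightarrow H^1(\overline C_t)$$
is an injective morphism of Hodge structures. The *level* of a Hodge structure, meaning the largest $|p-q|$ that occurs, is additive under tensor products. The target has level at most $1$, and $\mathbb V_t$ has level at least $1$. So $Q$ is zero or has level $0$. Therefore
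$$\kappa_t\big(H^{p,q}_{\rm prim}(X)\big)=0\quad\text{for }p\ne q. \tag{4}$$

*Step 2: the same component by residues.* Fix $t$. Put $q=\lceil(n-1)/3\rceil$, $p=n-q$ and $j=3q+1-n$. Then $p>q$ and $j\in\{0,1,2\}$. For any form $A$ of degree $j$, the class $\omega_A=\operatorname{Res}(A\Omega/F^{q+1})$ lies in $H^{p,q}_{\rm prim}(X)$, because $q$ is minimal.

Use $u$ as a local coordinate on $C_t$, and define a linear form on $\mathbb C^{n+1}$ by
$$\ell_u(z)=\det\big(\tfrac{d\iota_u}{du}z,\ \iota_u\varepsilon_0,\dots,\iota_u\varepsilon_n\big),$$
where $\varepsilon_0,\dots,\varepsilon_n$ is the standard basis. Since the image of $\iota_u$ moves, $\ell_u\ne0$ for general $u$. Pulling back along $\iota:\mathbb P^n\times C_t\to\mathbb P^{n+1}$ gives
$$\iota^*\frac{A\,\Omega}{F^{q+1}}=\pm\,du\wedge\frac{\ell_u\cdot(A\circ\iota_u)\,\Omega}{F_t^{q+1}}. \tag{5}$$

Residues with values in Hodge cohomology are defined by the filtered quasi-isomorphism between the logarithmic de Rham complex and the meromorphic one with its pole order filtration [D1, §3.1]. They commute with $\iota^*$, since $\iota^*X=Y_t\times C_t$ as divisors. On forms divisible by $du$, they are computed fibrewise.

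By (5), the class of $f_t^*\omega_A$ in $H^q(Y_t\times C_t,\Omega^p)$ therefore has the component
$$\pm\,[\ell_u\cdot(A\circ\iota_u)]\otimes du\ \in\ H^{p-1,q}_{\rm prim}(Y_t)\otimes H^0(C_t,\Omega^1).$$
Here we identify $H^{p-1,q}_{\rm prim}(Y_t)$ with $R(F_t)_{j+1}$ by (a). This element is the restriction to $C_t$ of the component of $\kappa_t(\omega_A)$ of type $(p-1,q)\otimes(1,0)$. It vanishes by (4).

Every form of degree $j$ on $\mathbb C^{n+1}$ is of the form $A\circ\iota_u$. So $\ell_u$ annihilates $R(F_t)_j$, and hence annihilates $R(F_t)_n$. The pairing
$$R(F_t)_1\times R(F_t)_n\to R(F_t)_{n+1}$$
is perfect, and $R(F_t)_1$ is the space of all linear forms. Thus $\ell_u=0$, a contradiction. ∎

By Beauville's criterion [Be, Proposition 2], Theorem C also shows that multiplication by a general linear form $R(F)_2\to R(F)_3$ is injective.

## 6. The counterexample for ample line bundles

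The following is a weighted version of the Fermat pencil in [Be, §7]. The weights turn that pencil into a complete ample linear system.

**Proof of Proposition D.** Choose pairwise coprime integers $a_1,\dots,a_n\ge2$ and a common multiple $d>2+\sum a_i$. Let
$$X=\Big\{x_0^d+x_1^d+\sum_{i=1}^n y_i^{d/a_i}=0\Big\}\subset\mathbb P(1,1,a_1,\dots,a_n).$$
The punctured affine cone over $X$ is smooth. The group $\mathbb C^*$ acts freely on it, because every point has at least two nonzero coordinates and the weights are pairwise coprime. So $X$ is smooth and $L=\mathcal O_X(1)$ is an ample line bundle. By adjunction, $K_X=\mathcal O_X(d-2-\sum a_i)$ is ample. In particular $X$ is not uniruled.

The affine cone is normal, so $H^0(X,L)=\langle x_0,x_1\rangle$. The member $x_1=tx_0$ of $|L|$ is
$$\Big\{(1+t^d)x_0^d+\sum_{i=1}^n y_i^{d/a_i}=0\Big\}\subset\mathbb P(1,a_1,\dots,a_n).$$
For $1+t^d\ne0$ it is smooth and connected. Rescaling $x_0$ identifies it with the member $t=0$. ∎

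For example, one may take the surface $x_0^{12}+x_1^{12}+y_1^6+y_2^4=0$ in $\mathbb P(1,1,2,3)$.

## References

- [Ba] B. Bakker, *A short proof of a conjecture of Matsushita*, Adv. Math. 482 (2025).
- [Be] A. Beauville, *Maximal variation of linear systems*, arXiv:2511.22329.
- [BMMN] M. Boij, J. Migliore, R. M. Miró-Roig, U. Nagel, *Lefschetz properties of complete intersections and maximal variation of hyperplane sections*, arXiv:2610.25521.
- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
- [BFJ] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009).
- [BP] D. Bricalli, G. P. Pirola, *On the maximal variation problem and Lefschetz pencils*, arXiv:2606.27893.
- [CG] X. Chen, F. Gounelas, *Isotrivial smooth curves on surfaces*, arXiv:2607.19256.
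- [D1] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [D2] P. Deligne, *La conjecture de Weil I, II*, Publ. Math. IHÉS 43 (1974) and 52 (1980).
- [DH] Y. Dutta, D. Huybrechts, *Maximal variation of curves on K3 surfaces*, Tunisian J. Math. 4 (2022).
- [El] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).
- [Gr] M. Green, *The period map for hypersurface sections of high degree of an arbitrary variety*, Compositio Math. 55 (1985).
- [HM] C. Hacon, J. McKernan, *On Shokurov's rational connectedness conjecture*, Duke Math. J. 138 (2007).
- [HMP] J. Harris, B. Mazur, R. Pandharipande, *Hypersurfaces of low degree*, Duke Math. J. 95 (1998).
- [Ha] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.
- [La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
- [Pa] A. Patel, *Moduli of linear sections of a general hypersurface*, arXiv:1605.01788.
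- [PRT] A. Patel, E. Riedl, D. Tseng, *Moduli of linear slices of high degree smooth hypersurfaces*, Algebra Number Theory 18 (2024).
- [Sch] C. Schnell, *Residues and filtered D-modules*, Math. Ann. 354 (2012).
- [Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press, 2003.
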